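\documentclass{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dmu}{\,\mathrm d\mu}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Static spacetimes with many black holes]{Static vacuum spacetimes
with positive cosmological constant and many black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

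\begin{abstract}
We prove that the static vacuum Einstein equations in $3+1$ dimensions with
positive cosmological constant have regular solutions with any number of
black holes inside a cosmological horizon. The black holes are small and lie
near a non-degenerate central configuration of the Newtonian $N$-body
problem. In particular, black hole uniqueness fails for these equations. The
proof carries over a reduction used by Ye and by Lamm, Metzger and Schulze
to construct local foliations by spheres.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the static vacuum equations
\begin{equation}\label{eq:static}
  \nabla^2V=V(\Ric_g-3g),\qquad \Delta V=-3V
\end{equation}
for a function $V$ on a compact connected Riemannian three-manifold $(M,g)$
with boundary. They state that $-V^2dt^2+g$ solves the vacuum Einstein
equations with cosmological constant $\Lambda=3$. Equivalently, the
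Riemannian metric $G=V^2dt^2+g$ satisfies
\begin{equation}\label{eq:einstein}
  \Ric_G=3G .
\end{equation}
A smooth solution is called a \emph{static triple} if $V>0$ in the interior
and $V=0$ on $\partial M$. The components of $\partial M$ are the
\emph{horizons}. On each of them $|\nabla V|$ is a positive constant, the
\emph{surface gravity}.

For $\Lambda=0$, the theorems of Israel \cite{Is}, Robinson \cite{Ro} and
Bunting and Masood-ul-Alam \cite{BM} show that an asymptotically flat static
vacuum black hole is the Schwarzschild solution. In particular, several
black holes cannot be in equilibrium. For $\Lambda>0$ the classical static
triples are the de Sitter, Schwarzschild--de Sitter and Nariai solutions and
their quotients. They have at most two horizons. By Kobayashi \cite{Ko} and
Lafontaine \cite{La} they are the only locally conformally flat ones.
Uniqueness theorems are known under further assumptions on the area of the
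boundary \cite{BGH}, on the curvature \cite{Am}, or on the set where $V$ is
maximal \cite{BoM,BCM}. Ambrozio \cite{Am} also showed that the universal
cover of a static triple is compact and bounded by spheres. Hence it is
$S^3$ with finitely many balls removed.

The black hole uniqueness problem for $\Lambda>0$ asks whether the classical
list is complete. Dias, Gibbons, Santos and Way \cite{DGSW} gave strong
evidence that it is not. They observed that the cosmological repulsion can
balance the attraction of two black holes, and they computed such binaries
numerically. We are not aware of an existence proof, even for two black
holes. Hintz has glued black holes into de Sitter space \cite{Hi1} and along
timelike geodesics \cite{Hi2}, but these constructions do not produce static
spacetimes.

We answer the question by a method developed for small spheres. Ye \cite{Ye}
constructed foliations by spheres of constant mean curvature, and Lamm,
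Metzger and Schulze \cite{LMS} constructed foliations by spheres of Willmore
type, around a non-degenerate critical point of the scalar curvature. In
both problems translations give the linearized operator an approximate
kernel. The center of the sphere is therefore treated as an unknown. The
equation is solved transversally to the kernel, and its component in the
kernel turns out to be, to leading order, the gradient of the scalar
curvature at the center. We replace the small sphere by $N$ small
Schwarzschild black holes. The role of the scalar curvature is then taken by
\begin{equation}\label{eq:F}
  \CF(\xi)=\frac12\sum_{j=1}^N m_j|\xi_j|^2
  +\sum_{i<j}\frac{m_im_j}{|\xi_i-\xi_j|},
  \qquad \xi=(\xi_1,\dots,\xi_N)\in(\bR^3)^N,
\end{equation}
where $m_1,\dots,m_N>0$. The critical points of $\CF$ are the \emph{central
configurations} of celestial mechanics.

Let $\xi^*$ be a central configuration. Since $\CF$ is invariant under
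rotations, the space
$\CT=\{(\theta\times\xi_j^*)_j\mid\theta\in\bR^3\}$ lies in the kernel of
its Hessian. Let $\Gamma\subset O(3)$ be a group, possibly trivial, whose
elements permute the points, $A\xi^*_j=\xi^*_{A(j)}$, with $m_{A(j)}=m_j$.
Put
\[
  \CY=\{\xi\in(\bR^3)^N\mid A\xi_j=\xi_{A(j)}
  \text{ for all }A\in\Gamma\text{ and all }j\}.
\]
We call $\xi^*$ \emph{non-degenerate relative to $\Gamma$} if the kernel of
the Hessian of $\CF|_\CY$ at $\xi^*$ is contained in $\CT$. Our result is as
follows.

\begin{theorem}\label{thm:main}
Let $N\ge2$ and $m_1,\dots,m_N>0$, and let $\xi^*$ be a central
configuration that is non-degenerate relative to $\Gamma$. For every
sufficiently small $\eps>0$ there are points
$p_j=\eps^{1/3}(\xi_j^*+o(1))$ and a $\Gamma$-invariant static triple
$(M,g,V)$ with
\[
  M=\{x\in\bR^3\mid |x|\le2\}\setminus\bigcup_{j=1}^N B_{\eps m_j/2}(p_j).
\]
As $\eps\to0$, the pair $(g,V)$ converges in $C^2_{loc}$ on
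$\{0<|x|\le2\}$ to the de Sitter solution. After rescaling by $\eps^{-1}$
about $p_j$, it converges in $C^2_{loc}$ to the Schwarzschild solution of
mass $m_j$.
\end{theorem}

Such configurations exist for every $N$ and all masses. This has the
following consequences.

\begin{corollary}\label{cor:main}
Let $N\ge2$.
\begin{enumerate}
\item The sphere $S^3$ with $N+1$ balls removed carries infinitely many
non-isometric static triples. Thus every simply connected manifold allowed
by Ambrozio's theorem occurs.
\item If $N\ge3$, these triples can be chosen to have no continuous
symmetry.
\item The connected sum of $N$ copies of $S^1\times S^2$ carries a metric
that is not locally conformally flat and for which \eqref{eq:static} has a
non-zero solution $V$.
\end{enumerate}
\end{corollary}

In section~\ref{sec:ansatz} we superpose the de Sitter and Schwarzschild
metrics and expand the Ricci tensor of the result. In
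section~\ref{sec:linear} we determine the approximate kernel and prove
uniform linear estimates. In section~\ref{sec:equation} we solve a gauged
form of \eqref{eq:einstein} transversally to the kernel and compute the
remaining component. Section~\ref{sec:metric} removes this component
together with the gauge term, which proves Theorem~\ref{thm:main}. Examples
and the proof of Corollary~\ref{cor:main} are in section~\ref{sec:symmetry}.

\subsection*{Remarks}
The Newtonian balance condition for black holes in de Sitter space is the
starting point of \cite{DGSW}. Gluing Einstein metrics in the Bianchi gauge
is a standard technique, see \cite{Bi,An}. Lemma~\ref{lem:kernel} is an
infinitesimal form of Israel's theorem and is not claimed to be new. We
include a proof, which uses the conformal metric of \cite{BM} and an
integral identity in the spirit of \cite{Ro}. Our examples say nothing about
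the conjecture of \cite{BGH} that de Sitter space is the only simply
connected static triple with one horizon.

\section{The Ricci operator on superposed black holes}\label{sec:ansatz}

In this section we define an approximate solution and compute its error.
Consider a metric $G=e^{2U}dt^2+e^{2W}\gamma$, where $U$, $W$ and the metric
$\gamma$ are defined on a domain $M\subset\bR^3$. Write
$e_0=e^{-U}\partial_t$ and $a\odot b=a\otimes b+b\otimes a$. The formulas
for warped products and conformal changes give
\begin{equation}\label{eq:ricci}
\begin{aligned}
  \Ric_G|_{TM}&=\Ric_\gamma-\nabla^2(U+W)+dW\otimes dW-dU\otimes dU
     +dU\odot dW\\
  &\quad-\big(\Delta W+\la dW,dU+dW\ra\big)\gamma,\\
  e^{2W}\Ric_G(e_0,e_0)&=-\Delta U-\la dU,dU+dW\ra .
\end{aligned}
\end{equation}
The right hand sides refer to $\gamma$, and the mixed components vanish. We
denote the Euclidean metric by $g_E$ and Euclidean derivatives by $D$.

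We use two exact solutions. The de Sitter metric $G_{dS}$ is given on
$\{|x|\le2\}$ by $\gamma=g_E$ and
\[
  U_0=\log\frac{4-|x|^2}{4+|x|^2},\qquad W_0=-\log\Big(1+\frac{|x|^2}4\Big).
\]
If $t$ has period $2\pi$, this is the round $S^4$, and $\{x=0\}$ is a great
circle. The Schwarzschild metric of mass $2$ is given on $\{|y|\ge1\}$ by
\[
  G_S=V_S^2\,ds^2+(1+|y|^{-1})^4g_E,\qquad V_S=\frac{|y|-1}{|y|+1}.
\]
If $s$ has period $16\pi$, this is a smooth Ricci flat metric on
$\bR^2\times S^2$.

Let $\xi$ range over a small closed ball around $\xi^*$ in $(\bR^3)^N$, on
which $|\xi_i-\xi_j|\ge10c>0$ for $i\ne j$. Constants $C$ are independent of
$\xi$ and $\eps$, and $o(1)$ tends to zero with $\eps$, uniformly in $\xi$.
Put
\[
  \ell=\eps^{1/3},\quad r_0=c\ell,\quad p_j=\ell\xi_j,\quad
  a_j=\frac{\eps m_j}2,\quad y_j=\frac{x-p_j}{a_j},\quad
  \rho=\min_j|x-p_j|.
\]
Let $M=\{|x|\le2,\ |y_j|\ge1\text{ for all }j\}$. Fix a smooth function
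$\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on
$[3,\infty)$. For $1\le j\le N$ define
\[
  U_j=\chi(4|x|)\log\frac{|y_j|-1}{|y_j|+1},\qquad
  W_j=2\chi(4|x|)\log(1+|y_j|^{-1}).
\]
Let $U^j$ be the sum of all $U_i$ with $0\le i\le N$ and $i\neq j$, and set
\[
  U=\sum_{i=0}^NU_i-\sum_{j=1}^N\chi(|y_j|)\big(U^j-U^j(p_j)\big).
\]
Define $W^j$ and $W$ in the same way. The approximate solution is
\[
  G_0=e^{2U}dt^2+e^{2W}g_E .
\]

On the ball $\{|x-p_j|\le3r_0\}$ we have $\rho=|x-p_j|$. Since
$\eps=\ell^3$, we also have
\begin{equation}\label{eq:external}
  |D^kU^j|+|D^kW^j|\le C_k\ell^{2-k}\qquad(k\ge0)
\end{equation}
there. On this ball we use the \emph{inner coordinates} $y=y_j$ and
$s=e^{U^j(p_j)}t/\mu_j$, where $\mu_j=a_je^{W^j(p_j)}=a_j(1+o(1))$. By
\eqref{eq:external},
\begin{equation}\label{eq:inner}
  G_0=\mu_j^2(G_S+q_j),\qquad |\nabla^kq_j|_{G_S}\le C_k\,\eps\ell\,|y|^{1-k},
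\end{equation}
and $q_j=0$ for $|y|\le2$. On $\{\rho\ge r_0\}$ we have instead
\begin{equation}\label{eq:outer}
  \rho^k|\nabla^k(G_0-G_{dS})|\le C_k\,\eps/\rho,
\end{equation}
and $G_0=G_{dS}$ for $|x|\ge1$.

We call a tensor field on $\bR\times\operatorname{int}M$ \emph{static} if it
is invariant under translations and the reflection of $t$. Near a component
of $\partial M$ we regard a static tensor as a tensor on the corresponding
\emph{local model}, an open subset of $S^4$ or of $\bR^2\times S^2$.
Regularity always means regularity on these models, including the two-spheres
that lie over $\partial M$. In this sense $G_0$ is smooth. The period of $t$
differs from model to model. This is harmless, since all tensors are
independent of $t$.

For a static metric $G=V^2dt^2+g$ we integrate over $M$ with the measure
$\mathrm d\mu_G=V\,\mathrm{dvol}_g$, and we write $\mathrm d\mu_S$ in the
case of $G_S$. Integration by parts produces no boundary terms at the
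horizons. For a static tensor $T$ let
\[
  \|T\|_{k,\sigma}=\sup_M\rho^\sigma\Big(\sum_{i=0}^k\rho^i|\nabla^iT|
  +\rho^{k+\frac12}[\nabla^kT]_{\frac12}\Big).
\]
The norms refer to $G_0$. The H\"older seminorm is taken on a ball whose
radius is a small fixed multiple of $\rho$. We take this ball in the local
model if $|y_j|\le3$ for some $j$ or if $|x|\ge1$, and in $\bR\times M$
otherwise. On these balls $\rho^{-2}G_0$ has uniformly bounded geometry, so
Schauder estimates hold with uniform constants.

The gradient of $\CF$ with respect to $\xi_j$ is denoted by $\nabla_j\CF$.

\begin{proposition}\label{prop:error}
The tensor $\CE=\Ric_{G_0}-3G_0$ satisfies $\|\CE\|_{0,9/4}\le C\eps$. On
the annulus $2\eps^{-1/2}\le|y_j|\le3\eps^{-1/2}$ we have, in inner
coordinates, $|\CE|_{G_S}\le C\eps\ell|y|^{-2}$ and
\begin{equation}\label{eq:stress}
  \Big(\CE-\frac12(\tr_{G_S}\CE)\,G_S\Big)\Big(\frac y{|y|},z\Big)
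  =\frac{2\eps\ell}{|y|^2}\big(\la\nabla_j\CF(\xi),z\ra+o(1)|z|\big)
\end{equation}
for all $z\in\bR^3$.
\end{proposition}

\begin{proof}
Where $|y_j|\le3$ for some $j$, or $|x|\ge\frac12$, the first claim follows
from \eqref{eq:inner} and \eqref{eq:outer}. In the remaining region $U$ and
$W$ are the sums of the $U_i$ and $W_i$, and each pair $(U_i,W_i)$ defines
an exact solution. For $\gamma=g_E$ the right hand sides of \eqref{eq:ricci}
consist of a linear part and a quadratic form in $(DU,DW)$. Put
$J_i=(DU_i,DW_i)$. It follows that
\begin{equation}\label{eq:cross}
  \big(\CE|_{TM},\,e^{2W}\CE(e_0,e_0)\big)
  =\sum_{0\le i<k\le N}B(J_i,J_k)+3(e^{2W_0}-e^{2W})(g_E,1)
\end{equation}
with a bilinear map $B$ that has constant coefficients.

We have $|J_0|\le C(\rho+\ell)$ and $|J_i|\le C\eps|x-p_i|^{-2}$ for
$i\ge1$. Of two distances $|x-p_i|$ and $|x-p_k|$, at least one exceeds
$r_0$. Finally $|W-W_0|\le C\eps/\rho$. Hence
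$\rho^2|\CE|\le C\eps(\rho+\ell)$. Each derivative costs a factor
$\rho^{-1}$, and the first claim follows.

On the annulus, $\rho$ is comparable to $\eps^{1/2}$, which is $o(\ell)$.
There
\[
  J_j=(v,-v)+o(1),\qquad v=\eps m_j\frac{x-p_j}{|x-p_j|^3},\qquad |v|\le C,
\]
and by \eqref{eq:external}
\[
  \sum_{i\ne j}J_i=(b,b')+o(\ell),\qquad
  b=DU^j(p_j),\quad b'=DW^j(p_j),\quad |b|+|b'|\le C\ell .
\]
The terms of the sum in \eqref{eq:cross} that do not contain $J_j$ are
$O(\ell^2)$, and the last term is $O(\eps^{1/2})$. Inserting the above into
\eqref{eq:ricci}, we find in the coordinates $x$ that
\begin{align*}
  \CE|_{TM}&=-2\,v\odot b+\la v,b+b'\ra g_E+o(\ell),\\
  e^{2W}\CE(e_0,e_0)&=-\la v,b+b'\ra+o(\ell).
\end{align*}
After subtracting half the trace, $b'$ drops out and the spatial part
becomes
\[
  -2\,v\odot b+2\la v,b\ra g_E+o(\ell).
\]
Since $v$ is radial, its value on $(y/|y|,z)$ is
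$-2|v|\la b,z\ra+o(\ell)|z|$. Passing to inner coordinates multiplies the
components by $a_j^2$, and $a_j^2|v|=\eps m_j|y|^{-2}$. It remains to note
that
\[
  m_jb=\ell\Big(-m_j\xi_j+\sum_{i\ne j}m_im_j
  \frac{\xi_j-\xi_i}{|\xi_j-\xi_i|^3}\Big)+o(\ell)
  =-\ell\,\nabla_j\CF(\xi)+o(\ell).\qedhere
\]
\end{proof}

\section{The linearized operator}\label{sec:linear}

For a metric $G$ let $\beta h=-\dv h+\frac12d\tr h$ be the Bianchi operator,
let $\delta^*\omega$ be the symmetrized covariant derivative of a one-form,
and let $\Delta_L=\nabla^*\nabla+\dots$ be the Lichnerowicz Laplacian. Put
$L=\nabla^*\nabla-\Ric$, acting on one-forms or vector fields. We recall the
identities
\begin{equation}\label{eq:identities}
  2D\Ric(h)=\Delta_Lh-2\delta^*\beta h,\qquad
  \beta\Ric_G=\beta G=0,\qquad 2\beta\delta^*=L .
\end{equation}

We begin with the Schwarzschild metric. For $z\in\bR^3$ let
\[
  u_z=(1+|y|^{-2})\la z,y\ra,\qquad k_z=\nabla^2u_z .
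\]
In terms of the area radius $r=|y|+2+|y|^{-1}$ we have
$u_z=(r-2)\la z,y/|y|\ra$. This function is smooth and harmonic on
$(\bR^2\times S^2,G_S)$. Therefore $k_z=\frac12\CL_{\nabla u_z}G_S$ is trace
free and divergence free, and $\Delta_Lk_z=0$. It represents a translation
of the black hole, and $|\nabla^ik_z|\le C_i|z||y|^{-2-i}$. For $z\ne0$ the
component $k_z(e_0,e_0)=\la\nabla V_S,\nabla u_z\ra/V_S$ does not vanish
identically on $\{|y|<2\}$. By rotational symmetry there is thus a constant
$c_0>0$ with
\begin{equation}\label{eq:c0}
  \int\chi(|y|)\la k_z,k_{z'}\ra\dmu_S=c_0\la z,z'\ra .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $h$ be a smooth static symmetric two-tensor on $(\bR^2\times S^2,G_S)$
with $\Delta_Lh=0$ and $|h|\to0$ at infinity. Then $h=k_z$ for some
$z\in\bR^3$.
\end{lemma}

\begin{proof}
\emph{Step 1: decay and gauge.} Kato's inequality gives
$\Delta|h|\ge-C|y|^{-3}$. On the other hand
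$\Delta|y|^{-3/4}\le-\frac18|y|^{-11/4}$ for large $|y|$. The maximum
principle and interior estimates yield $\nabla^ih=O(|y|^{-3/4-i})$ for all
$i$. By \eqref{eq:identities} we have
$\nabla^*\nabla\beta h=\beta\Delta_Lh=0$. So $\beta h=0$ by the maximum
principle, and hence $D\Ric(h)=0$.

\emph{Step 2: the conformal equations.} For a static metric $V^2ds^2+g$ with
$0\le V<1$ put
\[
  w=\frac{1-V}{1+V},\qquad \gamma=(1+w)^{-4}g,\qquad f=w^{-2}.
\]
Apply \eqref{eq:ricci} with $U=\log\frac{1-w}{1+w}$ and $W=2\log(1+w)$. The
metric is Ricci flat if and only if, with respect to $\gamma$,
\[
  \Delta w=0,\qquad
  (1-w^2)\Ric_\gamma=6\,dw\otimes dw-2w\nabla^2w-2|dw|^2\gamma .
\]
In this case $\gamma$ is scalar flat, and the trace free Hessian of $f$ is
\begin{equation}\label{eq:hessf}
  (\nabla^2f)^\circ=f(f-1)\Ric_\gamma .
\end{equation}
Write $(d^\nabla T)_{ijk}=\nabla_iT_{jk}-\nabla_jT_{ik}$ and
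$(\alpha\wedge T)_{ijk}=\alpha_iT_{jk}-\alpha_jT_{ik}$. On a scalar flat
three-manifold the Ricci identity reads
\[
  d^\nabla\nabla^2f=-df\wedge\Ric_\gamma-\Ric_\gamma(\nabla f,\cdot)\wedge\gamma .
\]
We apply $d^\nabla$ to \eqref{eq:hessf} and multiply by $(f-1)/f$. The
result is
\begin{equation}\label{eq:codazzi}
  d^\nabla\big((f-1)^2\Ric_\gamma\big)=\alpha\wedge\gamma
\end{equation}
for some one-form $\alpha$.

For $G_S$ we have $\gamma=g_E$ and $f=|y|^2$. Let $(\dot\gamma,\dot f)$ be
the variation induced by $h$. It is smooth on $\{|y|\ge1\}$, and $\dot f=0$
on $\{|y|=1\}$. By Step 1, $\dot\gamma=O(|y|^{-3/4})$ and
$\dot f=O(|y|^{9/4})$, with the corresponding bounds for derivatives. Since
$D\Ric(h)=0$, the linearizations of all the above equations hold. In
particular $E=D\Ric_{g_E}(\dot\gamma)$ is trace free and divergence free.
The linearization of \eqref{eq:hessf} shows that
$D^iE=O(|y|^{-15/4-i})$.

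\emph{Step 3: $E$ vanishes.} Let $T=(f-1)^2E$ and $T_k=T_{jk}dy^j$. By
\eqref{eq:codazzi} there is a one-form $\alpha$ with
$dT_k=\alpha\wedge dy^k$ for $k=1,2,3$. Then $d\alpha\wedge dy^k=0$ for all
$k$, so $d\alpha=0$. As $\{|y|\ge1\}$ is simply connected, we may write
$\alpha=-d\varphi$. The forms $T_k+\varphi\,dy^k$ are closed and $T$ is
symmetric. Hence there is a function $\psi$ with
\[
  D^2\psi=T+\varphi g_E,\qquad\text{and therefore}\qquad 2\,d\varphi=\dv T .
\]
The tensor $T$ vanishes to second order on the unit sphere, so $\varphi$ is
constant there. After subtracting a multiple of $|y|^2$ from $\psi$, we have
$D^2\psi=0$ on the unit sphere. After subtracting a linear function, we also
have $D\psi=0$ there. At infinity $T$ and $\varphi$ are $O(|y|^{1/4})$, so
$D\psi=O(|y|^{5/4})$. Since $E$ is trace free and divergence free,
\[
  \int_{1\le|y|\le R}(f-1)^2|E|^2=\int_{1\le|y|\le R}\la E,D^2\psi\ra
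  =\int_{|y|=R}E\Big(\frac y{|y|},D\psi\Big)=O(R^{-1/2}).
\]
Thus $E=0$.

\emph{Step 4: $h$ is a Lie derivative.} In dimension three, $E=0$ implies
that the linearized curvature tensor of $\dot\gamma$ vanishes. By
Saint-Venant's theorem, $\dot\gamma=\CL_Xg_E$ for a smooth vector field $X$
on $\{|y|\ge1\}$. The pair $(0,\dot f-Xf)$ again solves the linearized
equations. By \eqref{eq:hessf},
\[
  \dot f-Xf=c_1+\la z,y\ra+c_2|y|^2
\]
with constants $c_1,c_2$ and $z$. The linearization of $\Delta w=0$ says
that $|y|^{-3}(\dot f-Xf)$ is harmonic, so $c_1=0$. Adding a constant vector
to $X$ removes $z$.

The quantity $|df|^2_\gamma/f$ equals $4$ for $G_S$. Its variation is
therefore $4c_2$. On the horizon it equals $256\,|\nabla V|_g^2$. The
variation of $|\nabla V|^2_g$ on the horizon is a multiple of
$h(e_0,e_0)-h(n,n)$, where $n$ is the unit normal. This difference vanishes,
because $h$ is smooth and invariant under the rotations of $\bR^2$. Hence
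$c_2=0$, and $h=\CL_XG_S$ on $\{|y|>1\}$.

\emph{Step 5: the vector field.} The second derivatives of $X$ are linear
combinations of first derivatives of $\dot\gamma$, so $D^2X=O(|y|^{-7/4})$.
Consequently $DX$ tends to a skew-symmetric matrix. After subtracting a
rotation, which is a Killing field of $G_S$, we have
$D^iX=O(|y|^{1/4-i})$ for $i\le2$.

From $\beta h=0$ we get $\nabla^*\nabla X=0$. The Euclidean Laplacian of the
components of $X$ is therefore $O(|y|^{-11/4})$. Subtracting a Newtonian
potential and using Liouville's theorem, we see that $X$ tends to a constant
$z$ at infinity. The function $|X-\nabla u_z|$ is bounded and subharmonic on
$\{|y|>1\}$, and it tends to zero at infinity. The function $\log V_S$ is
harmonic for $G_S$. It tends to $-\infty$ at the horizon and to zero at
infinity. The maximum principle gives
$|X-\nabla u_z|+\tau\log V_S\le0$ for all $\tau>0$. Hence $X=\nabla u_z$ and
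$h=k_{2z}$.
\end{proof}

The rotations of de Sitter space give a second approximate kernel, this time
for $L$. Let $Y_z(y)=z+O(|z|/|y|)$ be the vector of components of
$\nabla u_z$ in the coordinates $y$. For $\theta\in\bR^3$ define a vector
field on $M$, in the coordinates $x$, by
\[
  K_\theta=\theta\times x+\sum_{j=1}^N\chi\Big(\frac{|x-p_j|}{r_0}\Big)
  \big(Y_{\theta\times p_j}(y_j)-\theta\times p_j\big).
\]
For $|x-p_j|\le2r_0$ it is given in inner coordinates by
\begin{equation}\label{eq:Kinner}
  K_\theta=\theta\times y+\frac{\ell}{a_j}\nabla u_{\theta\times\xi_j}.
\end{equation}
In particular $K_\theta$ is smooth on the local models. For the rest of this
section $G$ is a static metric with $\|G-G_0\|_{2,1/4}\le C_0\eps$, where
$C_0$ is any fixed constant. Estimates that involve $G$ may depend on $C_0$.

\begin{lemma}\label{lem:K}
We have $\|K_\theta\|_{2,0}\le C|\theta|$ and
\[
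  \|\CL_{K_\theta}G_0\|_{0,9/4}\le C\eps|\theta|,\qquad
  \|L_GK_\theta\|_{0,5/2}\le C\eps|\theta| .
\]
On $\{|y_j|\le3\}$ we have, in inner coordinates,
\begin{equation}\label{eq:LieK}
  \frac12\mu_j^{-2}\CL_{K_\theta}G
  =\frac{\ell}{a_j}\big(k_{\theta\times\xi_j}+o(1)|\theta|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $|\theta|=1$. All bounds below hold together with their scale invariant
derivatives of the required order. By definition
$|K_\theta|\le C(\rho+\ell)$.

Suppose that $|x-p_j|\le2r_0$. By \eqref{eq:Kinner}, $K_\theta$ is
annihilated by the operator $L$ of $\mu_j^2G_S$. The Lie derivative of this
metric along $K_\theta$ has norm at most $C\eps\ell\rho^{-2}$. By
\eqref{eq:inner}, the metrics $G_0$ and $G$ differ from $\mu_j^2G_S$ by
$O(\ell\rho)$ and $O(\ell\rho+\eps\rho^{-1/4})$, respectively. This gives
\eqref{eq:LieK} and
\[
  |\CL_{K_\theta}G_0|\le C(\eps\ell\rho^{-2}+\ell^2),\qquad
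  |L_GK_\theta|\le C\ell\rho^{-2}(\ell\rho+\eps\rho^{-1/4}).
\]

Suppose that $\rho\ge2r_0$. The field $\theta\times x$ is a Killing field of
$G_{dS}$ of size $O(\rho)$, and $K_\theta-\theta\times x=O(\eps)$. Both
$G_0$ and $G$ differ from $G_{dS}$ by $O(\eps/\rho)$. Hence
$|\CL_{K_\theta}G_0|\le C\eps\rho^{-1}$ and
$|L_GK_\theta|\le C\eps\rho^{-2}$. The claims follow, since $\ell^3=\eps$.
\end{proof}

Let $P=\Delta_L-6$, taken with respect to $G_0$. For
$\lambda=(\lambda_1,\dots,\lambda_N)\in(\bR^3)^N$ let $Z(\lambda)$ be the
two-tensor that equals $\chi(|y|)k_{\lambda_j}$ in the inner coordinates of
the $j$-th black hole and vanishes elsewhere. We impose the following
conditions on symmetric two-tensors $h$ and one-forms $\omega$:
\begin{align}
  \int\chi(|y_j|)\la h,k_z\ra_{G_S}\dmu_S&=0
    \quad\text{for all $j$ and all }z\in\bR^3,\label{eq:orth1}\\
  \int_M\omega(K_\theta)\dmu_{G_0}&=0
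    \quad\text{for all }\theta\in\bR^3.\label{eq:orth2}
\end{align}

\begin{lemma}\label{lem:linear}
The following holds for small $\eps$.
\begin{enumerate}
\item For every static symmetric two-tensor $F$ of class $C^{0,\frac12}$
there is a unique pair $(h,\lambda)$, with $h$ static and of class
$C^{2,\frac12}$, that satisfies $Ph=F+Z(\lambda)$ and \eqref{eq:orth1}.
Moreover
\[
  \|h\|_{2,1/4}+\eps^{1/4}|\lambda|\le C\|F\|_{0,9/4}.
\]
\item Every static one-form $\omega$ of class $C^{2,\frac12}$ with
\eqref{eq:orth2} satisfies
\[
  \|\omega\|_{2,1/2}\le C\|L_G\omega\|_{0,5/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the estimate in (1) fails. Then there is a sequence with
$\eps\to0$, $\|h\|_{2,1/4}+\eps^{1/4}|\lambda|=1$ and $\|F\|_{0,9/4}\to0$.
We pass to subsequences without further mention.

In the $j$-th inner coordinates, $\eps^{1/4}\mu_j^{-2}h$ converges in
$C^2_{loc}$ to a static tensor $h_\infty$ on $\bR^2\times S^2$, and
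$\eps^{1/4}\lambda_j$ converges to some $z$. The limit satisfies
\eqref{eq:orth1} and
\[
  \Delta_Lh_\infty=\chi k_z,\qquad
  |h_\infty|+|y||\nabla h_\infty|\le C|y|^{-1/4}.
\]
Pair this equation with $k_z$ and integrate by parts. The boundary terms on
$\{|y|=R\}$ are $O(R^{-5/4})$, so $z=0$ by \eqref{eq:c0}. Now
Lemma~\ref{lem:kernel} and \eqref{eq:orth1} give $h_\infty=0$.

Since $\|Z(\lambda)\|_{0,9/4}\le C\eps^{1/4}|\lambda|\to0$, the Schauder
estimates provide points $x_\eps$ at which $\rho^{1/4}|h|$ is bounded below
by a positive constant. By the previous paragraph,
$\rho(x_\eps)/\eps\to\infty$. There are two cases.

If $\rho(x_\eps)\to0$, we rescale about $x_\eps$ by $\rho(x_\eps)^{-1}$. The
metrics converge to the flat metric on $\bR\times(\bR^3\setminus\Sigma)$,
where $\Sigma$ is finite and not empty. The tensors $\rho(x_\eps)^{1/4}h$
converge to a non-zero static tensor. Its components are harmonic on
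$\bR^3\setminus\Sigma$ and bounded by
$C\operatorname{dist}(\cdot,\Sigma)^{-1/4}$. The singularities are
removable, so the components vanish by Liouville's theorem. This is a
contradiction.

If $\rho(x_\eps)$ is bounded below, then $h$ converges to a non-zero
solution of $(\Delta_L-6)h_\infty=0$ on $S^4\setminus\{x=0\}$ with
$|h_\infty|\le C|x|^{-1/4}$. The circle $\{x=0\}$ has codimension three. A
cut-off argument shows that $h_\infty$ is a distributional solution on
$S^4$, and hence smooth. On trace free tensors $\Delta_L-6$ equals
$\nabla^*\nabla+2$, which is injective. On multiples of the metric it acts
as $-\Delta-6$. This is injective as well, because the eigenvalues of
$-\Delta$ on $S^4$ are $0,4,10,\dots$. This contradiction proves the
estimate.

For existence, fix $\eps$ and take a large constant $A$. The Lax--Milgram
theorem solves $(P+A)h=F$ weakly among static tensors. By averaging test
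tensors over the isometries generated by translation and reflection of $t$,
we see that $h$ is a weak solution in the usual sense on each local model.
By elliptic regularity, $P+A$ is an isomorphism between the static H\"older
spaces. Hence $P$ is Fredholm of index zero. Adding the $3N$ unknowns
$\lambda$ and the $3N$ conditions \eqref{eq:orth1} does not change the
index. Surjectivity therefore follows from the estimate.

The proof of (2) uses the same three limits, with weight $\rho^{1/2}$. On
$\bR^2\times S^2$ the limit solves $\nabla^*\nabla\omega_\infty=0$ and
decays, so it vanishes by the maximum principle. The flat limit is excluded
as before. On $S^4$ we obtain a smooth static solution of
$\nabla^*\nabla\omega_\infty=3\omega_\infty$. Its divergence solves
$(-\Delta-6)\dv\omega_\infty=0$ and therefore vanishes. Then
$2\beta\delta^*\omega_\infty=0$ and an integration by parts give
$\delta^*\omega_\infty=0$. The static Killing fields of $S^4$ are the fields
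$\theta\times x$. Condition \eqref{eq:orth2} passes to the limit by
dominated convergence, and it shows that $\omega_\infty=0$.
\end{proof}

\section{The equation}\label{sec:equation}

In this section we solve a gauged form of \eqref{eq:einstein} up to a term
$Z(\lambda)$, and we compute $\lambda$. For a static symmetric two-tensor
$h$ put
\[
  \omega(h)=\beta_{G_0}h-G_0(K_{\theta(h)},\cdot),
\]
where $\theta(h)\in\bR^3$ is chosen so that $\omega(h)$ satisfies
\eqref{eq:orth2}. The $L^2$-products of the fields $K_\theta$ converge to
those of the fields $\theta\times x$ in de Sitter space. Hence $\theta(h)$
is well defined and linear in $h$, and $|\theta(h)|\le C\|h\|_{2,1/4}$. With
$G=G_0+h$ define
\[
  \Phi(h)=2\Ric_G-6G+2\delta_G^*\,\omega(h).
\]

\begin{lemma}\label{lem:solve}
There is a constant $C_0$ with the following property. For small $\eps$ and
every $\xi$ there is a unique pair $(h,\lambda)$, with $h$ static and
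$\|h\|_{2,1/4}\le C_0\eps$, that satisfies \eqref{eq:orth1} and
\begin{equation}\label{eq:gauged}
  \Phi(h)=Z(\lambda).
\end{equation}
The tensor $h$ is smooth, and $\lambda$ depends continuously on $\xi$. If
$\xi\in\CY$, then $h$ is $\Gamma$-invariant and $\lambda\in\CY$.
\end{lemma}

\begin{proof}
Write $\Phi(h)=2\CE+Ph+Q(h)$. By \eqref{eq:identities}, $Q(h)$ consists of
two parts. The first is the usual remainder, which is at least quadratic in
$h$ and its first two derivatives. The second is
$-2\delta_G^*\big(G_0(K_{\theta(h)},\cdot)\big)$.

Consider the ball $\|h\|_{2,1/4}\le2C_0\eps$. Since $\rho\ge\eps/C$, its
elements satisfy $\|h\|_{2,0}\le C\eps^{3/4}$. So the first part has
Lipschitz constant $C\eps^{3/4}$ as a map from $\|\cdot\|_{2,1/4}$ to
$\|\cdot\|_{0,9/4}$. The second part equals $-\CL_{K_{\theta(h)}}G_0$ plus
products of $\nabla h$ with $K_{\theta(h)}$. By Lemma~\ref{lem:K} it has
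Lipschitz constant $C\eps$. Thus $Q(0)=0$ and
\begin{equation}\label{eq:Q}
  \|Q(h)-Q(h')\|_{0,9/4}\le C\eps^{3/4}\|h-h'\|_{2,1/4}
\end{equation}
on this ball.

Map $h$ to the solution given by Lemma~\ref{lem:linear}(1) for
$F=-2\CE-Q(h)$. By Proposition~\ref{prop:error} and \eqref{eq:Q}, we can
choose $C_0$ so that, for small $\eps$, this map is a contraction from the
ball of radius $2C_0\eps$ into the ball of radius $C_0\eps$. This gives
existence and uniqueness. Once the vectors $\theta(h)$ and $\lambda$ are
fixed, \eqref{eq:gauged} is a quasilinear elliptic system with smooth
coefficients. Hence $h$ is smooth.

To prove continuity, fix $\eps$ and let $\xi^k\to\xi$. Identify the domains
by diffeomorphisms that tend to the identity, are translations near the
black holes, and equal the identity for $|x|\ge1$. Identify static tensors
through their components $h(e_0,e_0)$ and $h|_{TM}$. A subsequence of the
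solutions for $\xi^k$ converges in $C^2$ to a solution for $\xi$ in the ball
of radius $2C_0\eps$. By uniqueness it is the solution found above.

Finally, all our constructions commute with orthogonal maps and with
relabelling the black holes. The last claim therefore follows from
uniqueness as well.
\end{proof}

\begin{lemma}\label{lem:force}
For $j=1,\dots,N$ we have
\[
  \lambda_j=\frac{16\pi}{c_0}\,\eps\ell\,\big(\nabla_j\CF(\xi)+o(1)\big).
\]
\end{lemma}

\begin{proof}
We work in the $j$-th inner coordinates and use the metric $G_S$ throughout.
Let $R=\eps^{-1/2}$, $\eta=\chi(|y|/R)$ and $|z|=1$. The support of $\eta$
lies in $\{|x-p_j|\le r_0\}$. Pairing \eqref{eq:gauged} with $\eta k_z$
gives
\begin{equation}\label{eq:pair}
  c_0\la\lambda_j,z\ra=\int\eta\,\la2\CE+Ph+Q(h),k_z\ra\dmu_S .
\end{equation}
We first show that the terms containing $h$ are $o(\eps\ell)$. Recall that
$\eps\ell=\eps^{4/3}$.

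The tensor $\hat h=\mu_j^{-2}h$ satisfies
$|\nabla^i\hat h|\le C\eps^{3/4}|y|^{-1/4-i}$ for $i\le2$. By
\eqref{eq:inner}, and since $\eps|y|\le C\ell$, we have
\[
  |Ph-\Delta_L\hat h|\le C\eps\ell\,\eps^{3/4}|y|^{-5/4}.
\]
As $|k_z|\le C|y|^{-2}$, this difference contributes
$O(\eps\ell\,\eps^{3/4})$. The tensor $\Delta_L(\eta k_z)$ is supported in
$\{2R\le|y|\le3R\}$ and is $O(R^{-4})$ there. Hence
\[
  \int\eta\la\Delta_L\hat h,k_z\ra\dmu_S
  =\int\la\hat h,\Delta_L(\eta k_z)\ra\dmu_S
  =O(\eps^{3/4}R^{-5/4})=O(\eps^{11/8}).
\]
By \eqref{eq:Q} we have $\|Q(h)\|_{0,9/4}\le C\eps^{7/4}$. In inner
coordinates this means $|Q(h)|\le C\eps^{3/2}|y|^{-9/4}$, which contributes
$O(\eps^{3/2})$.

It remains to treat $\CE$. By \eqref{eq:inner},
\[
  \CE=\CE'+O(\eps^2\ell^2),\qquad \CE'=D\Ric_{G_S}(q_j)-3\mu_j^2G_S .
\]
The error contributes $O(\eps^2\ell^2R)=o(\eps\ell)$ to \eqref{eq:pair}. By
the linearized Bianchi identity, $S=\CE'-\frac12(\tr\CE')G_S$ is divergence
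free. Since $k_z=\nabla^2u_z$ is trace free,
\[
  \int\eta\la\CE',k_z\ra\dmu_S=\int\eta\la S,\nabla^2u_z\ra\dmu_S
  =-\int S(\nabla\eta,\nabla u_z)\dmu_S .
\]
The last integrand is supported in the annulus of
Proposition~\ref{prop:error}. There $\eps^2\ell^2=o(\eps\ell|y|^{-2})$, so
$S$ satisfies both estimates of that proposition. Moreover
$\nabla u_z=z+o(1)$, and $G_S$ is Euclidean up to $o(1)$. The last
expression therefore equals
\[
  -8\pi\eps\ell\,\la\nabla_j\CF(\xi),z\ra\int_{2R}^{3R}\eta'(r)\,dr+o(\eps\ell)
  =8\pi\eps\ell\,\la\nabla_j\CF(\xi),z\ra+o(\eps\ell).
\]
Together with \eqref{eq:pair} this proves the claim.
\end{proof}

\section{The static metric}\label{sec:metric}

In this section we choose $\xi$ so that $\lambda$ and $\omega(h)$ both
vanish. Lemma~\ref{lem:force} cannot control the components of $\lambda$ in
the directions of rotations, because $\CF$ is constant in these directions.
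They are controlled by the Bianchi identity, which shows that the total
torque is negligible compared to the forces. Let $(h,\lambda)$ be as in
Lemma~\ref{lem:solve}, and write $G=G_0+h$ and $\omega=\omega(h)$.

\begin{lemma}\label{lem:torque}
We have $\|\omega\|_{2,1/2}\le C\eps^{-1/2}|\lambda|$. Moreover, for all
$\theta\in\bR^3$,
\[
  \Big|\sum_{j=1}^N\la\lambda_j,\theta\times\xi_j\ra\Big|
  \le o(1)\,|\theta|\,|\lambda| .
\]
\end{lemma}

\begin{proof}
Apply $\beta_G$ to \eqref{eq:gauged}. By \eqref{eq:identities},
\[
  L_G\omega=\beta_GZ(\lambda).
\]
The right hand side is supported where $\rho$ is comparable to $\eps$, and
it has size $O(\eps^{-3}|\lambda|)$. So its norm $\|\cdot\|_{0,5/2}$ is at
most $C\eps^{-1/2}|\lambda|$. The first claim follows from
Lemma~\ref{lem:linear}(2).

Evaluate the equation on $K_\theta$ and integrate by parts on both sides.
This gives
\[
  \int_M\omega(L_GK_\theta)\dmu_G
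  =\frac12\int_M\Big\la Z(\lambda)-\frac12\big(\tr_GZ(\lambda)\big)G,\,
  \CL_{K_\theta}G\Big\ra_G\dmu_G .
\]
By the first claim and Lemma~\ref{lem:K}, the left hand side is bounded by
\[
  C\eps^{1/2}|\theta||\lambda|\int_M\rho^{-3}\dmu_G
  \le C\eps^{1/2}|\log\eps|\,|\theta||\lambda|=o(\ell)|\theta||\lambda| .
\]
On $\{|y_j|\le3\}$ we have $G=\mu_j^2(G_S+o(1))$ and
$\mathrm d\mu_G=\mu_j^3(1+o(1))\,\mathrm d\mu_S$. Recall that
$\mu_j/a_j=1+o(1)$ and that $k_{\lambda_j}$ is trace free. By
\eqref{eq:LieK} and \eqref{eq:c0}, the right hand side equals
\[
  c_0\ell\sum_{j=1}^N\la\lambda_j,\theta\times\xi_j\ra
  +o(\ell)|\theta||\lambda| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\CN$ be the orthogonal complement of $\CT\cap\CY$ in $\CY$, and let
$\Pi$ be the orthogonal projection onto $\CN$. By assumption the Hessian of
$\CF$ at $\xi^*$ is non-degenerate on $\CN$. So there is a small closed ball
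around $\xi^*$ in $\xi^*+\CN$ on which $\xi^*$ is the only zero of
$\Pi\nabla\CF$, and this zero has degree $\pm1$.

By Lemmas~\ref{lem:solve} and~\ref{lem:force}, the continuous maps
\[
  \xi\mapsto\frac{c_0}{16\pi\eps\ell}\,\Pi\lambda(\xi)
\]
converge to $\Pi\nabla\CF$ uniformly on this ball. For small $\eps$ they
therefore have a zero $\xi=\xi(\eps)$, and $\xi(\eps)\to\xi^*$.

For this $\xi$ we have $\lambda\in\CY$ and $\Pi\lambda=0$, so
$\lambda\in\CT$. Write $\lambda_j=\theta\times\xi_j^*$ with
$|\theta|\le C|\lambda|$. Lemma~\ref{lem:torque} yields
\[
  |\lambda|^2=\sum_j\la\lambda_j,\theta\times\xi_j\ra
  +\sum_j\la\lambda_j,\theta\times(\xi_j^*-\xi_j)\ra\le o(1)|\lambda|^2 .
\]
Hence $\lambda=0$ for small $\eps$. The same lemma then gives $\omega=0$,
and \eqref{eq:gauged} reduces to $\Ric_G=3G$.

Since $G$ is static and $|h|\le C\eps^{3/4}$, we can write $G=V^2dt^2+g$
with
\[
  V=e^U\big(1+h(e_0,e_0)\big)^{1/2},\qquad g=e^{2W}g_E+h|_{TM}.
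\]
These solve \eqref{eq:static}, and $V>0$ in the interior of $M$.

In each local model, the fixed point set of the reflection of $t$ is a
smooth hypersurface. It consists of two copies of a collar of the horizon in
$M$, and $G$ induces a smooth metric on it. The function $e^U$ extends to it
as a smooth odd function with a simple zero at the horizon. The function
$h(e_0,e_0)$ is the difference between the full and the tangential trace of
$h$, so it is smooth and even. Thus $g$ and $V$ are smooth up to
$\partial M$, with $V=0$ and $dV\ne0$ there. The same argument shows that
$g$ and the odd extension of $V$ are smooth on the double of $M$.

The triple is $\Gamma$-invariant by Lemma~\ref{lem:solve}. The statements on
convergence follow from \eqref{eq:inner}, \eqref{eq:outer} and
$\|h\|_{2,1/4}\le C_0\eps$.
\end{proof}

\section{Symmetries and examples}\label{sec:symmetry}

By a \emph{continuous symmetry} of a static triple we mean a non-zero
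Killing field $X$ of $g$ that is tangent to $\partial M$ and satisfies
$XV=0$.

\begin{proposition}\label{prop:nokilling}
If the points $\xi_j^*$ do not lie on a line and $\eps$ is small, then the
triple of Theorem~\ref{thm:main} has no continuous symmetry.
\end{proposition}

\begin{proof}
Let $X$ be such a field. Its flow acts by isometries of $G$. These extend
continuously to the local models, and they are smooth there by the
Myers--Steenrod theorem. So $X$ is a smooth static Killing field of $G$, and
$L_GX=0$ by \eqref{eq:identities}.

Write $X=K_\theta+X'$, where $G(X',\cdot)$ satisfies \eqref{eq:orth2}.
Lemmas~\ref{lem:K} and~\ref{lem:linear}(2) give
$\|X'\|_{2,1/2}\le C\eps|\theta|$. On $\{|y_j|\le3\}$ it follows that
\[
  |\CL_{K_\theta}G|=|\CL_{X'}G|\le C\eps^{-1/2}|\theta| .
\]
Now $\ell/a_j$ is comparable to $\eps^{-2/3}$. Hence \eqref{eq:LieK} implies
$|\theta\times\xi_j|\le o(1)|\theta|$ for all $j$. Since the points
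$\xi_j^*$ are not collinear, this forces $\theta=0$. Then $X=0$, a
contradiction.
\end{proof}

Three classical families of central configurations satisfy the hypothesis of
Theorem~\ref{thm:main}.

\emph{Collinear configurations, with arbitrary masses} (Moulton \cite{Mo}).
Let $\Gamma$ be the group that fixes a line through the origin pointwise.
Then $\CY$ consists of the configurations on this line. For each ordering of
the points, $\CF|_\CY$ has positive definite Hessian and tends to infinity
at collisions and at infinity. Its minimum is a central configuration that
is non-degenerate relative to $\Gamma$. For $N=2$ and equal masses this is
the configuration underlying the binaries of \cite{DGSW}.

\emph{Regular polygons, with $N\ge3$ equal masses.} Let $\Gamma\subset O(3)$
be the full symmetry group of a regular $N$-gon centered at the origin. Then
$\CY$ consists of the multiples $\tau\xi$ of this polygon, and
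$\CF(\tau\xi)=c_1\tau^2+c_2/\tau$ for $\tau>0$, with $c_1,c_2>0$. The
minimum is non-degenerate. It is a critical point of $\CF$, because
$\nabla\CF\in\CY$ along $\CY$.

\emph{Equilateral triangles and regular tetrahedra, with arbitrary masses.}
Let $m$ be the total mass, $\bar\xi$ the center of mass and
$r_{ij}=|\xi_i-\xi_j|$. Then
\[
  \CF=\frac m2|\bar\xi|^2
  +\sum_{i<j}m_im_j\Big(\frac{r_{ij}^2}{2m}+\frac1{r_{ij}}\Big).
\]
For $N\le4$ the minimum is attained at $\bar\xi=0$ and $r_{ij}=m^{1/3}$. A
null vector of the Hessian preserves $\bar\xi$ and all $r_{ij}$ to first
order, so it lies in $\CT$. These configurations are thus non-degenerate
relative to the trivial group.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} to a collinear configuration. The manifold $M$
is $S^3$ with $N+1$ balls removed. The $j$-th black hole has area
$16\pi\eps^2m_j^2(1+o(1))$, so infinitely many of the triples are
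non-isometric. The cases of one and two horizons are realized by the de
Sitter and Schwarzschild--de Sitter solutions. This proves (1).

Claim (2) follows by applying Theorem~\ref{thm:main} and
Proposition~\ref{prop:nokilling} to a regular $N$-gon.

For (3), we saw in section~\ref{sec:metric} that $g$ and $V$ extend to a
smooth solution of \eqref{eq:static} on the double of $M$. The double is the
connected sum of $N$ copies of $S^1\times S^2$, and its fundamental group is
free of rank $N\ge2$. By \cite{Ko,La}, a closed locally conformally flat
three-manifold with a non-zero solution of \eqref{eq:static} is finitely
covered by $S^3$ or by $S^1\times S^2$. Hence our metric is not locally
conformally flat.
\end{proof}

\end{document}
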